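\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\BNS}{BNS}

\begin{document}
\title[Sharp uniform exponential growth]{Sharp uniform exponential growth for solvable and elementary amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a finitely generated elementary amenable group of exponential growth, every sufficiently deep finite index subgroup has a free semigroup generated in the ball of radius $2$ of any generating set, and has growth rate at least the golden ratio. For solvable groups the growth rate is at least $1+\sqrt2-\varepsilon$. All three constants are optimal. Along the way we prove that if a group and its derived group are finitely generated, then so is every term of its lower central series.
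\end{abstract}
\maketitle

\section{Introduction}

This note finds the best constants in a theorem of E. Breuillard \cite{Br} on the growth of solvable groups. It also extends that theorem, again with the best constants, to all elementary amenable groups.

We follow the notation of \cite{Br}. A generating set $\Sigma$ of a group $\Gamma$ is always finite, symmetric and contains $1$, so that $\Sigma^n$ is the ball of radius $n$. We write $\Gamma'$ for the derived group and $\gamma_k(\Gamma)$ for the lower central series.

\begin{definition}
Two elements are \textbf{positively independent} if they are free generators of a free semigroup. Let $d^+(\Sigma)$ be the least $n$ for which $\Sigma^n$ contains such a pair, and let $S_\Gamma(\Sigma)=\lim\frac1n\log\#\Sigma^n$. The \textbf{diameter of positive independence} and the \textbf{algebraic entropy} of $\Gamma$ are
\[
d^+_\Gamma=\sup_\Sigma d^+(\Sigma)\qquad\text{and}\qquad S_\Gamma=\inf_\Sigma S_\Gamma(\Sigma),
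\]
where $\Sigma$ ranges over all generating sets.
\end{definition}

By the work of Milnor \cite{Mil}, Wolf \cite{W} and Chou \cite{Chou}, a finitely generated elementary amenable group has exponential growth unless it is virtually nilpotent. Osin \cite{Os,Os2}, and Alperin \cite{Alp} for polycyclic groups, showed that in this case $S_\Gamma>0$. The entropy can nevertheless be arbitrarily small, even for solvable groups \cite{Os2,BdC}, and $d^+_\Gamma$ is unbounded already among metabelian groups \cite[Theorem 1.7]{Br}.

Breuillard discovered that for solvable groups universal bounds are restored in finite index. By \cite[Theorem 1.4]{Br}, a finitely generated solvable group that is not virtually nilpotent has a finite index subgroup $\Gamma_0$ all of whose finite index subgroups $\Gamma_1$ satisfy $d^+_{\Gamma_1}\le3$, and therefore $S_{\Gamma_1}\ge\frac13\log2$. He suggested looking at elementary amenable groups next. There the known estimates depend on the group. If $\Gamma$ has an $r$-step nilpotent quotient whose kernel is not finitely generated, they read $S_\Gamma\ge(\log2)/(3\cdot4^{r+1})$ and $d^+_\Gamma\le3^{2r+1}$, see \cite[Proposition 3.2]{Os2} and \cite[Section 6]{Br}. Sharp estimates are known for special families. Mann \cite{Mann} proved that non-semidirect HNN extensions have growth rate at least the golden ratio
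\[
\varphi=\tfrac{1+\sqrt5}{2},
\]
and Bucher and Talambutsa \cite{BT} computed the entropies of $BS(1,p)$ and $(\Z/p\Z)\wr\Z$ for $p$ prime, and of $\Z\wr\Z$.

Our main results are the following two theorems.

\begin{theorem}\label{main}
Let $\Gamma$ be a finitely generated elementary amenable group. Then exactly one of the following holds.

$(i)$ $\Gamma$ is virtually nilpotent.

$(ii)$ $\Gamma$ has a finite index subgroup $\Gamma_0$ such that every finite index subgroup $\Gamma_1\le\Gamma_0$ satisfies
\[
d^+_{\Gamma_1}\le2\qquad\text{and}\qquad S_{\Gamma_1}\ge\log\varphi .
\]
\end{theorem}

\begin{theorem}\label{solv}
Let $\Gamma$ be a finitely generated virtually solvable group that is not virtually nilpotent, and let $\varepsilon>0$. Then $\Gamma_0$ can be chosen in Theorem \ref{main} so that every finite index subgroup $\Gamma_1\le\Gamma_0$ also satisfies
\[
S_{\Gamma_1}\ge\log(1+\sqrt2)-\varepsilon .
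\]
\end{theorem}

No choice of $\Gamma_0$ improves any of these constants, and $\varepsilon$ cannot be dropped:

\begin{theorem}\label{sharp}
$(i)$ Every finite index subgroup $\Gamma_1$ of the elementary amenable group $A_5\wr\Z$ has $d^+_{\Gamma_1}=2$ and $S_{\Gamma_1}=\log\varphi$.

$(ii)$ Every finite index subgroup $\Gamma_1$ of the solvable group $BS(1,3)$ has $d^+_{\Gamma_1}=2$ and $S_{\Gamma_1}<\log(1+\sqrt2)$.
\end{theorem}

For solvable groups, going from $3$ to $2$ needs only a small change in the ping-pong of \cite{Br}. The constant $1+\sqrt2$ takes more work, and we use Roth's theorem for it. For elementary amenable groups the difficulty is to remove the dependence on the step $r$. We do so with the next result, which may be of independent interest.

\begin{theorem}\label{nil}
Let $G$ be a finitely generated group and $N$ a normal subgroup with $G/N$ nilpotent. Then $N$ is finitely generated if and only if $G'N$ is. In particular, if $G'$ is finitely generated, then so is $\gamma_k(G)$ for every $k$.
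\end{theorem}

Thus the criterion of Bieri, Neumann and Strebel \cite{BNS} for finite generation of the kernel of an abelian quotient holds without change for nilpotent quotients. A different criterion for nilpotent quotients, in terms of partial orders, is due to Klinge \cite{Kl}. Theorem \ref{nil} leads to the sharp form of the estimates of Osin and Breuillard quoted above, with no passage to a subgroup.

\begin{corollary}\label{kernel}
If a finitely generated group $\Gamma$ has a nilpotent quotient whose kernel is not finitely generated, then $d^+_\Gamma\le2$ and $S_\Gamma\ge\log\varphi$.
\end{corollary}

There is also a consequence unrelated to growth. Let $\mathcal I_g^b$ be the Torelli group of a surface of genus $g$ with $b\in\{0,1\}$ boundary components, and let $\mathrm{IA}_n$ be its analogue in $\mathrm{Aut}(F_n)$. Extending work of Ershov and He \cite{EH}, Church, Ershov and Putman \cite{CEP} proved that $\gamma_k(\mathcal I_g^b)$ and $\gamma_k(\mathrm{IA}_n)$, $k\ge3$, are finitely generated when $g\ge2k-1$ and $n\ge4k-3$. The dependence on $k$ can be removed.

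\begin{corollary}\label{torelli}
For $g\ge4$ and $n\ge4$, all terms of the lower central series and of the Johnson filtrations of $\mathcal I_g^b$ and $\mathrm{IA}_n$ are finitely generated.
\end{corollary}

\medskip
\textbf{Outline of the paper:} In Section 2 we play ping-pong in groups whose derived group is not finitely generated. Section 3 proves Theorem \ref{nil} and its two corollaries. Section 4 treats groups of affine maps of a line, and Section 5 deduces Theorems \ref{main} and \ref{solv}. The examples of Theorem \ref{sharp} are in Section 6, where we also see that Theorem \ref{main} fails for linear groups.

\section{Ping-pong on an ultrametric space}

All our lower bounds come from the following standard lemma (compare \cite{BT}).

\begin{lemma}[Ping-pong]\label{pp}
Let $\Gamma=\langle\Sigma\rangle$ act on a set $X$, let $D\subset X$ be non-empty, and let $g_i\in\Sigma^{\ell_i}$ for $1\le i\le N$, where $N\ge2$. Suppose that the sets $g_iD$ are pairwise disjoint subsets of $D$. Then the $g_i$ freely generate a free semigroup. If $0<\zeta<1$ and $\sum_i\zeta^{\ell_i}\ge1$, then $S_\Gamma(\Sigma)\ge\log(1/\zeta)$.
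\end{lemma}

\begin{proof}
Take two distinct positive words and cancel their common prefix. Either they now start with different letters and send $D$ to disjoint sets, or one is empty and the other sends $D$ into some $g_iD\ne D$. So they are distinct in $\Gamma$. Counting positive words with $g_i$ given weight $\ell_i$, we get
\[
\sum_n\#\Sigma^n\,\zeta^n\ \ge\ \sum_k\Big(\sum_i\zeta^{\ell_i}\Big)^k=\infty .
\]
The series on the left has radius of convergence $e^{-S_\Gamma(\Sigma)}$.
\end{proof}

Let us call $\Gamma$ \emph{golden} if every generating set $\Sigma$ contains elements $x,y$ such that $x$ and $yx$ satisfy the hypothesis of Lemma \ref{pp} for some action of $\Gamma$. Since $\varphi^{-1}+\varphi^{-2}=1$, a golden group has $d^+_\Gamma\le2$ and $S_\Gamma\ge\log\varphi$. A finitely generated group with a golden quotient is golden.

Now let $G=\langle\Sigma\rangle$, with Cayley graph having edges $\{g,gs\}$, $s\in\Sigma$. A \emph{character} is a non-zero homomorphism $\chi:G\to\R$. Let $\BNS(G)$ be the set of characters for which the subgraph spanned by $\{\chi\ge0\}$ is connected. This set does not depend on $\Sigma$ (see \cite{Str}). We use the following result.

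\begin{theorem}[{\cite[Theorem B1]{BNS}}]\label{bns}
Let $G$ be finitely generated and $G'\le N\le G$. Then $N$ is finitely generated if and only if $\BNS(G)$ contains every character vanishing on $N$.
\end{theorem}

Fix a character $\chi$. For $g,h\in G$, let $b(g,h)$ be the supremum, over all edge paths from $g$ to $h$, of the least value of $\chi$ at a vertex of the path. The function $b$ is symmetric. We have $b(g,h)\le\min\{\chi(g),\chi(h)\}$, with equality when $g$ and $h$ are equal or adjacent. Concatenating and translating paths gives
\begin{equation}\label{b}
b(g,k)\ge\min\{b(g,h),b(h,k)\},\qquad b(kg,kh)=b(g,h)+\chi(k).
\end{equation}
The next lemma is a form of K. Brown's description \cite{Bro} of the complement of $\BNS(G)$ by actions on $\R$-trees.

\begin{lemma}\label{ultra}
Suppose that $\chi\notin\BNS(G)$, and pick $x\in\Sigma$ with $\chi(x)>0$. Then
\[
d(g,h)=\lim_{n\to\infty}e^{-b(gx^n,hx^n)}
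\]
is an ultrametric pseudo-distance on $G$ that is not identically zero. It satisfies $d(1,x)=0$ and $d(kg,kh)=e^{-\chi(k)}d(g,h)$.
\end{lemma}

\begin{proof}
We have $b(gx^n,gx^{n+1})=\chi(gx^n)\ge b(gx^n,hx^n)$, and likewise with $g$ and $h$ exchanged. By (\ref{b}), the sequence $b(gx^n,hx^n)$ is therefore non-decreasing, so the limit exists. The first equality also gives $d(1,x)=0$. The ultrametric inequality and the scaling rule follow from (\ref{b}).

Suppose that $d\equiv0$, and let $\chi(g)\ge0$. For large $n$ some path joins $x^n$ to $gx^n$ within $\{\chi\ge0\}$. Together with the paths $1,x,\dots,x^n$ and $gx^n,\dots,gx,g$, it joins $1$ to $g$ within $\{\chi\ge0\}$. Hence $\chi\in\BNS(G)$, a contradiction.
\end{proof}

\begin{proposition}\label{derived}
A finitely generated group $G$ whose derived group is not finitely generated is golden.
\end{proposition}

\begin{proof}
Let $\Sigma$ be a generating set. By Theorem \ref{bns} there is a character $\chi\notin\BNS(G)$. Take $x$ and $d$ as in Lemma \ref{ultra}, and identify points of $G$ at distance $0$. We obtain an ultrametric space $X$ with more than one point. The group $G$ acts on $X$ transitively, $g$ multiplies distances by $e^{-\chi(g)}$, and $x$ fixes the class $o$ of $1$.

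Some $y\in\Sigma$ moves $o$. As $y^{-1}$ moves $o$ too, we may assume that $\chi(y)\ge0$. Put $R=d(o,yo)>0$, and let $D$ be the closed ball of radius $R$ about $o$. Then $xD$ and $yxD$ lie in the open balls of radius $R$ about $o$ and $yo$ respectively. By the ultrametric inequality these are disjoint subsets of $D$.
\end{proof}

The pair $x,yx$ is the one used in \cite{BT} for actions on simplicial trees. Words in such a pair already appear in Milnor's argument \cite{Mil}.

\section{Kernels of nilpotent quotients}

The point of this section is that an invariant character lying outside the BNS invariant of a normal subgroup cannot be distorted in the ambient group. This is analogous to the fact that the shift is undistorted in the automorphism group of an infinite subshift \cite{CFKP}.

\begin{proposition}\label{undist}
Let $G$ be a group with generating set $T$, and let $H$ be a finitely generated normal subgroup. Let $\chi\notin\BNS(H)$ be a character of $H$ that is invariant under conjugation by $G$. Then there is a constant $C$ such that
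\[
|\chi(w)|\le C\ell\qquad\text{for all $\ell\ge1$ and all }w\in H\cap T^\ell .
\]
\end{proposition}

\begin{proof}
Fix a generating set $\Sigma$ of $H$, and let $b$, $x$, $d$ be as in Section 2 for the group $H$. For each $t\in T$ and $s\in\Sigma$, choose a path from $1$ to $tst^{-1}$ in the Cayley graph of $H$. Let $C$ bound $|\chi|$ on these finitely many paths.

Consider a path $g=g_0,\dots,g_k=h$ in $H$, and let $t\in T$. The points $tg_it^{-1}$ and $tg_{i+1}t^{-1}$ are joined by the left translate under $tg_it^{-1}$ of one of the chosen paths. Along this translate, $\chi\ge\chi(tg_it^{-1})-C=\chi(g_i)-C$. Hence $b(tgt^{-1},tht^{-1})\ge b(g,h)-C$. By iteration, $b(wgw^{-1},whw^{-1})\ge b(g,h)-C\ell$ for $w\in T^\ell$. If moreover $w\in H$, then by (\ref{b}) this becomes
\begin{equation}\label{lip}
\chi(w)+b(gw^{-1},hw^{-1})\ge b(g,h)-C\ell\qquad\text{for all }g,h\in H.
\end{equation}

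By Lemma \ref{ultra} there are $p,q\in H$ with $d(p,q)>0$. Take $g=px^n$ and $h=qx^n$. As $n\to\infty$, the number $b(g,h)$ stays bounded. On the other hand $b(g,gw^{-1})=\chi(g)+b(1,w^{-1})$ tends to $+\infty$, and so does $b(h,hw^{-1})$. In the inequality
\[
b(g,h)\ge\min\{b(g,gw^{-1}),\ b(gw^{-1},hw^{-1}),\ b(hw^{-1},h)\},
\]
the minimum must therefore be the middle term once $n$ is large. Thus $b(gw^{-1},hw^{-1})\le b(g,h)$, and (\ref{lip}) gives $\chi(w)\ge-C\ell$. The same holds for $w^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nil}]
Subgroups of the finitely generated nilpotent group $G/N$ are finitely generated. So if $N$ is finitely generated, then so is $G'N$.

For the converse put $H_i=\gamma_i(G)N$, so that $H_2=G'N$ and $H_i=N$ for large $i$. It suffices to show that if $i\ge2$ and $H_i$ is finitely generated, then $H_{i+1}$ is finitely generated. The group $H_i/H_{i+1}$ is central in $G/H_{i+1}$. By Theorem \ref{bns}, we must check that every character $\chi$ of $H_i$ vanishing on $H_{i+1}$ lies in $\BNS(H_i)$.

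Such a $\chi$ is invariant under conjugation by $G$. It is non-zero on $\gamma_i(G)$, hence on some commutator $[g,h]$ with $g\in G$ and $h\in\gamma_{i-1}(G)$. Since $[g,h]$ is central modulo $\gamma_{i+1}(G)$, we have $[g^n,h^n]\equiv[g,h]^{n^2}$ modulo $\gamma_{i+1}(G)$. Therefore
\[
\chi([g^n,h^n])=n^2\chi([g,h]),
\]
whereas $[g^n,h^n]$ has length $O(n)$ in $G$. By Proposition \ref{undist}, $\chi\in\BNS(H_i)$.

The last assertion of the theorem is the case $N=\gamma_k(G)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kernel}]
Let $N$ be the kernel. By Theorem \ref{nil}, $\Gamma'N$ is not finitely generated. Since $\Gamma'N/\Gamma'$ is finitely generated, $\Gamma'$ is not. Hence $\Gamma$ is golden by Proposition \ref{derived}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torelli}]
Let $G$ be $\mathcal I_g^b$ with $g\ge4$, or $\mathrm{IA}_n$ with $n\ge4$. Both $G$ and $G'$ are finitely generated, by \cite[Theorems A and D]{CEP} (for $\mathrm{IA}_n$ this is due to \cite{EH}). By Theorem \ref{nil} so is $\gamma_k(G)$. As $G/\gamma_k(G)$ is nilpotent, so is every subgroup of $G$ containing $\gamma_k(G)$. The $k$-th term of the Johnson filtration is such a subgroup.
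\end{proof}

\section{Proofs for subgroups of the affine group}

For a field $K$, let $\A(K)$ be the group of maps $z\mapsto az+c$ with $a\in K^\times$ and $c\in K$. Let $\pi:\A(K)\to K^\times$ be the multiplier $a$. Throughout this section we assume:
\begin{itemize}
\item[$(*)$] $K$ is a global field, $G\le\A(K)$ is finitely generated, the group $Q=\pi(G)$ is non-trivial and torsion-free, and the group $M\le K$ of translations in $G$ is non-trivial.
\end{itemize}
Since $QM=M$, the group $M$ is infinite. Let $Q^n$ be the group of $n$-th powers in $Q$, and put $G_n=G\cap\pi^{-1}(Q^n)$. This is a finite index subgroup of $G$.

For each place $v$ of $K$ fix an absolute value $|\cdot|_v$. In characteristic zero we take it to extend a standard absolute value of $\Q$. Let $V$ be the finite set of places at which $|\cdot|_v$ is non-trivial on $Q$, and for $u\in Q$ put
\[
\|u\|=\max_{v\in V}\big|\log|u|_v\big| .
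\]
The logarithmic height of $u\in Q$ is $O(\|u\|)$, so only finitely many $u\in Q$ have $\|u\|$ below a given bound. Since $Q$ is torsion-free and $\|u^n\|=n\|u\|$, there is $c_0>0$ such that $\|u\|\ge c_0n$ for all $n\ge1$ and all $u\in Q^n\setminus\{1\}$.

\subsection{Choosing two generators}

\begin{lemma}\label{pair}
Let $\Sigma$ generate a finite index subgroup of $G_n$. Then there are $v\in V$ and $x,y\in\Sigma$ such that, after an affine change of coordinate,
\[
x(z)=\alpha z,\qquad y(z)=\beta z+1,
\]
where $\delta=|\alpha|_v$ satisfies
\[
\delta\le e^{-c_0n},\qquad\delta\le|\beta|_v\le1,\qquad\|\alpha\|,\|\beta\|\le\log(1/\delta).
\]
\end{lemma}

\begin{proof}
Choose $(x,v)\in\Sigma\times V$ so that $\delta=|\pi(x)|_v$ is minimal. Since $\Sigma$ is symmetric, $\log(1/\delta)=\max_{s\in\Sigma}\|\pi(s)\|$. This is at least $c_0n$, because $\pi(\Sigma)\ne\{1\}$. Move the fixed point of $x$ to $0$. The group $\langle\Sigma\rangle$ contains a non-trivial translation, so some $y\in\Sigma$ moves $0$. Replacing $y$ by $y^{-1}$ if needed, we have $|\pi(y)|_v\le1$. Finally rescale so that $y(0)=1$.
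\end{proof}

\begin{proposition}\label{affgolden}
If $n\ge2/c_0$, then every finite index subgroup of $G_n$ is golden.
\end{proposition}

\begin{proof}
In Lemma \ref{pair} we have $\delta<\frac14$. Let $D=\{z\in K:|z|_v\le2\}$. Then $xD$ and $yxD$ lie in the open discs of radius $\frac12$ about $0$ and $1$.
\end{proof}

The rest of this section proves the following.

\begin{proposition}\label{aff}
For each $\varepsilon>0$ there is an $n$ such that every finite index subgroup of $G_n$ has entropy at least $\log(1+\sqrt2)-\varepsilon$.
\end{proposition}

\subsection{Positive characteristic}

If $K$ has characteristic $p$, the entropy can even be made arbitrarily large. Fix $N\ge2$ and $u\in Q\setminus\{1\}$. Choose a discrete valuation $\nu:K^\times\to\Z$ with $\nu(u)\ne0$, and a power $q$ of $p$ with $q>N|\nu(u)|$. Let $F$ be the subfield of $q$-th powers in $K$. The elements $1,u,\dots,u^{N-1}$ have distinct valuations modulo $q$, so they are linearly independent over $F$. Hence the $F$-span of $M$ has dimension at least $N$.

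Let $\Sigma$ generate a finite index subgroup $L$ of $G_q$, and take $x$, $v$ and the coordinate from Lemma \ref{pair}. All multipliers of $L$ lie in $F$. So the $F$-span $E$ of $\{s(0):s\in\Sigma\}$ is $L$-invariant, and it contains the finite index subgroup $M\cap L$ of $M$. Given $\tau\in M$, two of the elements $u^{qk}\tau$, $k\in\Z$, are congruent modulo $M\cap L$. Thus $E$ contains $f\tau$ for some $f\in F^\times$. It follows that $M\subset E$ and $\dim_FE\ge N$.

Choose $y_1,\dots,y_N\in\Sigma$ such that the $e_i=y_i(0)$ are linearly independent over $F$. Inverting $y_i$ multiplies $e_i$ by an element of $F^\times$, so we may assume that $|\pi(y_i)|_v\le1$. Let
\[
D=\Big\{\sum_jz_je_j:\ z_j\in F,\ |z_j|_v\le1\Big\}.
\]
The points of $y_ixD$ have $|z_i-1|_v<1$ and $|z_j|_v<1$ for $j\ne i$. So the sets $y_ixD$ are disjoint subsets of $D$, and Lemma \ref{pp} gives $S_L(\Sigma)\ge\frac12\log N$. Taking $N=6$ proves Proposition \ref{aff} in this case.

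\subsection{Characteristic zero: passing to a limit}

From now on $K$ is a number field. We need a classical consequence of Roth's theorem, whose proof we recall.

\begin{lemma}\label{roth}
For $v\in V$ and $\eta>0$ there is $c>0$ such that $|1-u|_v\ge ce^{-\eta\|u\|}$ for all $u\in Q\setminus\{1\}$.
\end{lemma}

\begin{proof}
Extend $|\cdot|_v$ to $\overline K$, and let $H$ be the absolute Weil height. By Roth's theorem \cite[Chapter 6]{BG}, for each $\theta\in\overline K$ there is $c(\theta)>0$ with $|w-\theta|_v\ge c(\theta)H(w)^{-3[K:\Q]}$ for all $w\in K\setminus\{\theta\}$. For $w\in Q$ this bound is at least $c(\theta)e^{-C\|w\|}$, where $C$ does not depend on $\theta$.

Fix an integer $k\ge C/\eta$. Write $u=aw^k$, with $w\in Q$ and $a$ in a fixed finite set of representatives of $Q/Q^k$. Then $|1-u|_v=|a|_v\prod_\theta|w-\theta|_v$, where $\theta$ runs over the $k$ distinct roots of $a\theta^k=1$. No factor vanishes, and all factors but one are bounded below by a positive constant. Hence $|1-u|_v\ge c'e^{-C\|w\|}$ for some $c'>0$ independent of $u$. To conclude, note that $k\|w\|\le\|u\|+\|a\|$.
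\end{proof}

Suppose that Proposition \ref{aff} fails for some $\varepsilon>0$, which we may take small. Put $\zeta_0=\sqrt2-1$ and $\zeta=e^\varepsilon\zeta_0<1$. For each $n$ there is then a generating set $\Sigma_n$ of a finite index subgroup $L_n\le G_n$ with
\begin{equation}\label{contra}
S_{L_n}(\Sigma_n)<\log(1/\zeta).
\end{equation}
Lemma \ref{pair} provides $x_n,y_n,\alpha_n,\beta_n,\delta_n$ and a place. We keep an infinite set of indices $n$ for which the place is the same, and write $|\cdot|$ for its absolute value. Fix a non-principal ultrafilter $\mathcal U$ on this set. We drop the index $n$, so that $\alpha$, $\beta$, $x$, $y$ denote sequences. For a Laurent polynomial $f$ in $\alpha,\beta$ with integer coefficients, define its \emph{order}
\[
\ord f=\lim_{\mathcal U}\frac{\log|f(\alpha_n,\beta_n)|}{\log\delta_n}\in\R\cup\{+\infty\}.
\]
Since $\delta_n\to0$, we have $\ord(fg)=\ord f+\ord g$ and $\ord(f+g)\ge\min\{\ord f,\ord g\}$, with equality in the latter if $\ord f\neq\ord g$. Also $\ord\alpha=1$ and $0\le\ord\beta\le1$.

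\begin{lemma}\label{cyc}
If $u=\alpha^i\beta^j$ has order $0$, then so does $1+u+\dots+u^{k-1}$ for each $k\ge1$.
\end{lemma}

\begin{proof}
The order of the sum is clearly non-negative. For those $n$ with $u_n=1$, the sum is the non-zero constant $k$. For the other $n$ we have $u_n^k\ne1$, as $Q$ is torsion-free. By Lemma \ref{roth} and the bound on $\|\alpha\|,\|\beta\|$, the absolute value of the sum is then at least
\[
\frac{|1-u_n^k|}{1+|u_n|}\ge\frac{c\,\delta_n^{\eta k(|i|+|j|)}}{1+|u_n|}.
\]
So the order is at most $\eta k(|i|+|j|)$, for every $\eta>0$.
\end{proof}

\begin{lemma}\label{crit}
Let $g_1,\dots,g_N$, $N\ge2$, be fixed words in $x^{\pm1},y^{\pm1}$, of lengths $\ell_i$. Suppose that, in some coordinate, $g_i(z)=\lambda_iz+c_i$ with $\lambda_i,c_i\in\Z[\alpha^{\pm1},\beta^{\pm1}]$. Suppose also that there is $t\ge0$ such that, for all $i$ and all $j\ne i$,
\begin{equation}\label{cond}
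\ord\lambda_i>0,\qquad\ord c_i\ge-t,\qquad\ord(c_i-c_j)<\ord\lambda_i-t .
\end{equation}
Then $\sum_i\zeta^{\ell_i}<1$.
\end{lemma}

\begin{proof}
Take $\eta>0$ so small that the last inequality still holds with $t+\eta$ in place of $t$. Put $R=\delta_n^{-t-\eta}$. For $\mathcal U$-almost all $n$ we have $|\lambda_i|\le\frac12$, $|c_i|\le R/2$ and $|c_i-c_j|>2R|\lambda_i|$ for all $i\neq j$. The $g_i$ then map the disc $\{|z|\le R\}$ into itself, with disjoint images. Now compare Lemma \ref{pp} with (\ref{contra}).
\end{proof}

\subsection{Characteristic zero: the words}

We now contradict Lemma \ref{crit}, whatever the value of $\ord\beta$. The words of the first case below, and those of the second case for $m=1$ and for $\rho=2$, are the ones that Bucher and Talambutsa \cite{BT} use on the Bass--Serre tree of $BS(1,p)$. The other words extend their pattern.

\medskip
\textbf{Case 1: $\ord\beta\in\{0,1\}$.} Put $g=y$ if $\ord\beta=0$, and $g=yx^{-1}$ if $\ord\beta=1$. In both cases $g(z)=uz+1$, where $u$ is a monomial of order $0$. For $j\in\Z$ we have $g^jx(z)=u^j\alpha z+c_j$, where $c_0=0$ and
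\[
c_i-c_j=u^j(1+u+\dots+u^{i-j-1})\qquad(i>j).
\]
By Lemma \ref{cyc} these differences have order $0$, while the multipliers have order $1$. So every finite family of the words $g^jx$ satisfies (\ref{cond}) with $t=0$.

If $g=y$, the word $g^jx$ has length $|j|+1$. If $g=yx^{-1}$, its reduced length is $|2j-1|$. The sum of $\zeta^{\mathrm{length}}$ over all $j\in\Z$ is accordingly
\[
\frac{\zeta(1+\zeta)}{1-\zeta}\qquad\text{or}\qquad\frac{2\zeta}{1-\zeta^2}.
\]
Both expressions equal $1$ at $\zeta_0$, so they exceed $1$ at $\zeta$. Some finite subfamily then contradicts Lemma \ref{crit}.

\medskip
\textbf{Case 2: $0<\ord\beta<1$.} Condition (\ref{cond}) and Lemma \ref{cyc} are unaffected if $\ord$ is multiplied by a positive constant. We normalize so that
\[
\ord\beta=1,\qquad\ord\alpha=\rho=m+r>1,\qquad m\in\Z,\quad0\le r<1 .
\]
For $\mathcal U$-almost all $n$ we have $\beta_n\ne1$. So we may rescale the coordinate to get $x(z)=\alpha z$ and $y(z)=\beta z+1-\beta$. Consider the words
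\[
A_k=xy^{-k}x,\qquad B_k=xy^kx^{-1}y,\qquad C=y^mx^{-1}y,\qquad E=xy^{-1}xy^{-1}x,
\]
where $B_0$ is read as $y$. Our family consists of
\[
x,\quad A_1,\dots,A_m,\quad B_0,\dots,B_{m-1},\quad C
\]
and one more word. This last word is $A_{m+1}$ if $r>0$. It is $E$ if $r=0$, in which case $m\ge2$.

The last word has length at most $m+3$. Using $\zeta_0(1+\zeta_0)=1-\zeta_0$, we find that the sum of $\zeta_0^{\mathrm{length}}$ over the family is at least
\[
2\zeta_0+\sum_{k=1}^{m}\big(\zeta_0^{k+2}+\zeta_0^{k+3}\big)+\zeta_0^{m+2}
=2\zeta_0+\zeta_0^2(1-\zeta_0^m)+\zeta_0^{m+2}=1 .
\]
To reach a contradiction it remains to verify (\ref{cond}). From $y^k(z)=\beta^kz+1-\beta^k$ we compute the multiplier $\lambda$ and the constant term $c$ of each word:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c}
&\lambda&c&\ord\lambda&\ord c\\ \hline
x&\alpha&0&\rho&+\infty\\
A_k&\alpha^2\beta^{-k}&-\alpha\beta^{-k}+\alpha&2\rho-k&\rho-k\\
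B_k&\beta^{k+1}&\beta^k-\beta^{k+1}+\alpha(1-\beta^k)&k+1&k\\
C&\alpha^{-1}\beta^{m+1}&1+\alpha^{-1}\beta^m-\alpha^{-1}\beta^{m+1}-\beta^m&1-r&-r\\
E&\alpha^3\beta^{-2}&(1+\alpha\beta^{-1})\,c(A_1)&3\rho-2&\rho-1
\end{array}
\]
When $r=0$, the value of $\ord c(C)$ comes from Lemma \ref{cyc} applied to $1+\alpha^{-1}\beta^m$.

Put $t=\max\{r,1-r\}$ if $r>0$, and $t=0$ if $r=0$. Then $t<1$, and the table gives the first two inequalities in (\ref{cond}). It also shows that every word of the family other than $x$ satisfies
\[
\ord c\le\ord\lambda-1\qquad\text{and}\qquad\ord c\le\rho-1=\ord\lambda(x)-1 .
\]
Hence the third inequality in (\ref{cond}) holds, in both directions, for every pair of words with
\begin{equation}\label{nocancel}
\ord(c_i-c_j)=\min\{\ord c_i,\ord c_j\}.
\end{equation}
This equality is automatic unless $\ord c_i=\ord c_j$, so only such pairs are left.

Suppose that $r>0$. Two orders coincide only if $r=\frac12$, and then only for $C$ and $A_{m+1}$. Up to terms of higher order,
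\[
c(C)-c(A_{m+1})=\alpha^{-1}\beta^m\,(1+\alpha^2\beta^{-2m-1}).
\]
The monomial $\alpha^2\beta^{-2m-1}$ has order $0$, so (\ref{nocancel}) follows from Lemma \ref{cyc}.

Suppose that $r=0$, and put $\kappa=\alpha\beta^{-m}$, a monomial of order $0$. Up to terms of higher order, for $0\le j\le m-1$,
\[
c(A_{m-j})=-\kappa\beta^j,\quad c(B_j)=\beta^j,\quad c(C)=1+\kappa^{-1},\quad c(E)=-\kappa\beta^{m-1}.
\]
The pairs of equal order, other than $\{A_1,E\}$, are therefore $\{B_j,A_{m-j}\}$, $\{B_{m-1},E\}$, $\{C,B_0\}$ and $\{C,A_m\}$. The leading parts of the differences are respectively
\[
(1+\kappa)\beta^j,\qquad(1+\kappa)\beta^{m-1},\qquad\kappa^{-1},\qquad\kappa^{-1}(1+\kappa+\kappa^2).
\]
By Lemma \ref{cyc}, these pairs all satisfy (\ref{nocancel}). Finally, $c(E)-c(A_1)=\alpha\beta^{-1}c(A_1)$ has order $2m-2$. This is less than both $\ord\lambda(A_1)=2m-1$ and $\ord\lambda(E)=3m-2$, so (\ref{cond}) holds for this pair too.

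The proof of Proposition \ref{aff} is complete. \qed

\section{Proof of Theorems \ref{main} and \ref{solv}}

We use two known reductions. The first was derived by Breuillard from the work of Groves \cite{Gro}.

\begin{theorem}[{\cite[Theorem 1.6 and Sections 4, 5]{Br}}]\label{groves}
A finitely generated solvable group that is not virtually nilpotent has a finite index subgroup with a homomorphism to $\A(F)$, for some field $F$, whose image is not virtually nilpotent.
\end{theorem}

\begin{theorem}[{\cite[Proposition 3.1]{Os2}}]\label{osin}
Let $\Gamma$ be a finitely generated elementary amenable group that is not virtually nilpotent. Then $\Gamma$ has a normal subgroup $N$ such that $\Gamma/N$ is virtually polycyclic, and either $\Gamma/N$ has exponential growth or $N$ is not finitely generated.
\end{theorem}

We first specialize the field in Theorem \ref{groves}.

\begin{lemma}\label{global}
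A finitely generated virtually solvable group that is not virtually nilpotent has a finite index subgroup that maps onto a group $G$ satisfying $(*)$.
\end{lemma}

\begin{proof}
By Theorem \ref{groves} we may start from a finitely generated subgroup of $\A(F)$ that is not virtually abelian. It contains an element whose multiplier $u$ has infinite order, and a translation by some $\tau\ne0$. Let $B\subset F$ be the finitely generated ring generated by the coefficients of its elements, and let $A\subset B$ be the subring generated by $u$. By \cite[Proposition 5.23]{AM}, there is a non-zero $a\in A$ with the following property: every homomorphism $f$ from $A$ to an algebraically closed field with $f(a)\ne0$ extends to $B$ in such a way that $f(\tau)\ne0$.

In characteristic $p$ the element $u$ is transcendental, and we let $f$ be the inclusion of $A$ in an algebraic closure of $\mathbb F_p(u)$. In characteristic zero we let $f$ embed $A$ in $\overline\Q$ if $u$ is algebraic. If $u$ is transcendental, we let $f:A\to\overline\Q$ send $u$ to an integer $\ge2$ with $f(a)\ne0$.

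In each case $f(B)$ generates a global field $K$. The image of our group in $\A(K)$ still has a multiplier of infinite order and a non-trivial translation. It remains to pass to the preimage of a torsion-free finite index subgroup of the group of multipliers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{solv}, and of Theorem \ref{main} for virtually solvable groups]
Let $\Gamma$ be virtually solvable and not virtually nilpotent, and take $G$ from Lemma \ref{global}. Let $n$ be a multiple of the integer given by Proposition \ref{aff}, with $n\ge2/c_0$. Let $\Gamma_0\le\Gamma$ be the preimage of $G_n$. A finite index subgroup $\Gamma_1\le\Gamma_0$ maps onto a finite index subgroup of $G_n$. By Proposition \ref{affgolden}, $\Gamma_1$ is golden. Entropy does not increase in quotients, so Proposition \ref{aff} gives $S_{\Gamma_1}\ge\log(1+\sqrt2)-\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
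Virtually nilpotent groups have polynomial growth, so $(i)$ and $(ii)$ exclude each other. Suppose that $(i)$ fails, and take $N$ from Theorem \ref{osin}.

If $\Gamma/N$ is not virtually nilpotent, we apply the previous proof to $\Gamma/N$ and let $\Gamma_0$ be the preimage of the subgroup found there. Every finite index subgroup of $\Gamma_0$ then has a golden quotient.

Otherwise $\Gamma/N$ has polynomial growth, so $N$ is not finitely generated. Let $\Gamma_0\supset N$ be a finite index subgroup with $\Gamma_0/N$ nilpotent, and let $\Gamma_1$ have finite index in $\Gamma_0$. Then $N\cap\Gamma_1$ has finite index in $N$, so it is not finitely generated, and $\Gamma_1/(N\cap\Gamma_1)$ is nilpotent. Corollary \ref{kernel} applies to $\Gamma_1$.
\end{proof}

\section{Extremal examples and linear groups}

\begin{proof}[Proof of Theorem \ref{sharp} $(i)$]
Let $P=\bigoplus_\Z A_5$ be the base group of $A_5\wr\Z$. A finite index normal subgroup of $A_5\wr\Z$ meets $P$ in a non-trivial, shift-invariant normal subgroup of $P$. Normal subgroups of $P$ are sums of factors, so this subgroup is all of $P$. Hence $\Gamma_1=P\rtimes k\Z\cong B\wr\Z$, where $B=A_5^k$ for some $k\ge1$. By Corollary \ref{kernel}, $d^+_{\Gamma_1}\le2$ and $S_{\Gamma_1}\ge\log\varphi$.

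For the reverse inequalities we construct generating sets that imitate the lamplighter group. Let $t$ be the shift in $B\wr\Z$, and let $b_1,\dots,b_N$ be all the involutions of $B$. They generate $B$. The subgroup generated by the commutators $[b_i,b_j]$ is normal with abelian quotient, so it equals the perfect group $B$.

Fix $\ell\ge2$. Let $a\in\bigoplus_\Z B$ take the value $b_i$ at the position $2^i\ell$, for $1\le i\le N$, and be trivial elsewhere. Then $a^2=1$. Put $a_j=t^jat^{-j}$. The differences $2^i-2^j$ with $i\ne j$ are pairwise distinct. So for $i\neq j$ and $h=(2^i-2^j)\ell$, the supports of $a$ and $a_h$ meet only in $2^i\ell$. The commutator $[a,a_h]$ thus equals $[b_i,b_j]$ at that position and is trivial elsewhere. It follows that $\Sigma_\ell=\{1,a,t,t^{-1}\}$ generates $B\wr\Z$. This set contains no positively independent pair, so $d^+_{\Gamma_1}=2$.

A word of length at most $n$ in $a,t^{\pm1}$ can be rewritten as a product of elements $a_j$ with $|j|\le n$, followed by a power of $t$. If $n<\ell$, these involutions $a_j$ have disjoint supports and commute. The value of the word in $B\wr\Z$ is then determined by its value in $(\Z/2\Z)\wr\Z$. So $\#\Sigma_\ell^n\le v_n$, where $v_n$ is the size of the ball of radius $n$ in $(\Z/2\Z)\wr\Z$ for the standard generators. By submultiplicativity,
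\[
S_{\Gamma_1}\le S_{\Gamma_1}(\Sigma_{n+1})\le\tfrac1n\log v_n\qquad\text{for every }n\ge1 .
\]
It is known that $\frac1n\log v_n\to\log\varphi$, see \cite{Par} and \cite{BT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp} $(ii)$]
A finite index subgroup $\Gamma_1$ of $BS(1,3)=\Z[\frac13]\rtimes\Z$ meets $\Z[\frac13]$ in $m\Z[\frac13]$ and projects onto $k\Z$, for some $m,k\ge1$. Hence $\Gamma_1\cong BS(1,q)=\langle a,t\mid tat^{-1}=a^q\rangle$ with $q=3^k$. Corollary \ref{kernel} gives $d^+_{\Gamma_1}\le2$. The relations $ta^{\pm1}=a^{\pm q}t$ and $a^{\pm1}t^{-1}=t^{-1}a^{\pm q}$ show that $\Sigma=\{1,a^{\pm1},t^{\pm1}\}$ contains no positively independent pair. So $d^+_{\Gamma_1}=2$.

Write $q=2j+1$. By the computation of Collins, Edjvet and Gill \cite{CEG}, in the form given in \cite{BT}, we have $S_{\Gamma_1}(\Sigma)=\log(1/\xi)$, where $\xi$ is the positive root of
\[
\xi+2\xi^2+\dots+2\xi^{j+1}=1 .
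\]
The full series $\xi+2\xi^2+2\xi^3+\cdots$ equals $1$ at $\sqrt2-1$. Therefore $\xi>\sqrt2-1$.
\end{proof}

Theorem \ref{main} cannot hold for all amenable groups, because of groups of intermediate growth. It also has no analogue for linear groups with a constant independent of the dimension. To see this, let $d\ge3$. Every finite index subgroup of $\mathrm{SL}_d(\Z)$ contains, for some $k\ge1$, the $d$ elementary matrices $e_{i,i+1}(k)$, $i\in\Z/d\Z$. The group $\Delta$ that they generate contains all the $e_{ij}(k^{d-1})$, so it has finite index by a theorem of Tits \cite{Tits}. Any $d-1$ of these generators generate a nilpotent group. Two words of length less than $d/2$ are therefore never positively independent, and $d^+_\Delta\ge d/2$.

Finally, the index of $\Gamma_0$ in our theorems depends on $\Gamma$, as it must by \cite{BdC} and \cite[Theorem 1.7]{Br}. We do not address whether polycyclic metabelian groups of exponential growth have entropy bounded away from $0$ without passing to a subgroup. As shown in \cite[Section 7]{Br}, this would imply Lehmer's conjecture.

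\begin{thebibliography}{99}

\bibitem{Alp} R. Alperin, \textit{Uniform exponential growth of polycyclic groups}, Geom. Dedicata \textbf{92} (2002), 105--113.

\bibitem{AM} M. Atiyah, I. Macdonald, \textit{Introduction to commutative algebra}, Addison-Wesley (1969).

\bibitem{BdC} L. Bartholdi, Y. de Cornulier, \textit{Infinite groups with large balls of torsion elements and small entropy}, Arch. Math. \textbf{87} (2006), 104--112.

\bibitem{BNS} R. Bieri, W. Neumann, R. Strebel, \textit{A geometric invariant of discrete groups}, Invent. Math. \textbf{90} (1987), 451--477.

\bibitem{BG} E. Bombieri, W. Gubler, \textit{Heights in Diophantine geometry}, Cambridge University Press (2006).

\bibitem{Br} E. Breuillard, \textit{On uniform exponential growth for solvable groups}, Pure Appl. Math. Q. \textbf{3} (2007), 949--967.

\bibitem{Bro} K. Brown, \textit{Trees, valuations, and the Bieri--Neumann--Strebel invariant}, Invent. Math. \textbf{90} (1987), 479--504.

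\bibitem{BT} M. Bucher, A. Talambutsa, \textit{Minimal exponential growth rates of metabelian Baumslag--Solitar groups and lamplighter groups}, Groups Geom. Dyn. \textbf{11} (2017), 189--209; arXiv:1506.03569.

\bibitem{Chou} C. Chou, \textit{Elementary amenable groups}, Illinois J. Math. \textbf{24} (1980), 396--407.

\bibitem{CEP} T. Church, M. Ershov, A. Putman, \textit{On finite generation of the Johnson filtrations}, J. Eur. Math. Soc. \textbf{24} (2022), 2875--2914.

\bibitem{CEG} D. Collins, M. Edjvet, C. Gill, \textit{Growth series for the group $\langle x,y\mid x^{-1}yx=y^l\rangle$}, Arch. Math. \textbf{62} (1994), 1--11.

\bibitem{CFKP} V. Cyr, J. Franks, B. Kra, S. Petite, \textit{Distortion and the automorphism group of a shift}, J. Mod. Dyn. \textbf{13} (2018), 147--161.

\bibitem{EH} M. Ershov, S. He, \textit{On finiteness properties of the Johnson filtrations}, Duke Math. J. \textbf{167} (2018), 1713--1759.

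\bibitem{Gro} J. Groves, \textit{Soluble groups with every proper quotient polycyclic}, Illinois J. Math. \textbf{22} (1978), 90--95.

\bibitem{Kl} K. Klinge, \textit{Sigma invariants for partial orders on nilpotent groups}, arXiv:2311.00620.

\bibitem{Mann} A. Mann, \textit{The growth of free products}, J. Algebra \textbf{326} (2011), 208--217.

\bibitem{Mil} J. Milnor, \textit{Growth of finitely generated solvable groups}, J. Differential Geom. \textbf{2} (1968), 447--449.

\bibitem{Os} D. Osin, \textit{The entropy of solvable groups}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 907--918.

\bibitem{Os2} D. Osin, \textit{Algebraic entropy of elementary amenable groups}, Geom. Dedicata \textbf{107} (2004), 133--151.

\bibitem{Par} W. Parry, \textit{Growth series of some wreath products}, Trans. Amer. Math. Soc. \textbf{331} (1992), 751--759.

\bibitem{Str} R. Strebel, \textit{Notes on the Sigma invariants}, arXiv:1204.0214.

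\bibitem{Tits} J. Tits, \textit{Syst\`emes g\'en\'erateurs de groupes de congruence}, C. R. Acad. Sci. Paris S\'er. A \textbf{283} (1976), 693--695.

\bibitem{W} J. Wolf, \textit{Growth of finitely generated solvable groups and curvature of Riemannian manifolds}, J. Differential Geom. \textbf{2} (1968), 421--446.

\end{thebibliography}
\end{document}
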